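\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\kb}[2]{|#1\rangle\langle#2|}

\begin{document}
\title{The power of thermal operations on coherent quantum states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Thermal operations generalize majorization to quantum systems in contact with a heat bath. They preserve the Gibbs state and commute with time evolution. We show that every channel with these two properties can be implemented by a thermal operation, to error $\varepsilon$ on all inputs, with work $k_BT\log(1/\varepsilon)$, whatever the dimension and the Hamiltonian. We determine the worst-case trade-off between work and error exactly; without work, the error is $1-64/(9\pi^2)$. As consequences, the one-shot work cost of any state transition is given by a semidefinite program up to a term that depends only on the accuracy, and we obtain the asymptotic conversion rate between arbitrary mixed states without an external source of coherence. In contrast, unassisted convertibility is undecidable, even at constant accuracy, and exact catalysis obeys new second laws that do not follow from Gibbs preservation and covariance.
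\end{abstract}

\section{Introduction}
\IEEEPARstart{A}{} central task of small-scale thermodynamics is to say which transitions $\rho\to\sigma$ are possible when a system interacts with a heat bath and energy is conserved. The channels that arise in this way,
\begin{equation}
 T(\rho)=\tr_{B'}\big[U(\rho\otimes\gamma_B)U^\dagger\big],
 \label{eqTO}
\end{equation}
with $\gamma_B$ a Gibbs state and $U$ an energy-conserving unitary, are called \emph{thermal operations}~\cite{Janzing,HO,BHORS}. If all Hamiltonians vanish, the resulting relation on states is majorization. M\"uller and Pastena~\cite{MP} placed majorization at the start of a sequence of relations that differ in the auxiliary systems they admit. An exactly returned catalyst leads to the R\'enyi entropies~\cite{Klimesh,Turgut}, and catalysts that may become correlated single out Shannon entropy. For states that commute with the Hamiltonian, the thermodynamic version of this picture is well understood~\cite{HO,BHORS,Second,Mueller}.

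Much less is known for states with coherence between energy levels. The definition~(\ref{eqTO}) ranges over baths of unbounded size, so most work has relied on two of its consequences: $T$ preserves the Gibbs state, and it is \emph{covariant}, that is, it commutes with time evolution~\cite{LJR,Cwiklinski}. Convertibility under channels with these two properties is decided by a semidefinite program~\cite{GourEtAl}. However, such channels can perform transitions that thermal operations cannot even approximate~\cite{Ding}, and their exact implementation can require work that grows without bound with the dimension and the energy range~\cite{Alexander}. It has therefore been unclear how much the tractable theory says about the physical one. The cost of implementing Gibbs-preserving channels is Problem~46 on the list of Open Quantum Problems~\cite{OQP}.

Here we prove that, at any fixed accuracy, \emph{a constant amount of work closes the gap}. With work $w$ at inverse temperature $\beta$, every covariant Gibbs-preserving channel can be implemented with error less than $e^{-\beta w}$. Theorem~\ref{TheMain} gives the exact worst-case error for each $w$. This yields the one-shot work cost of arbitrary transitions up to a term that depends only on the accuracy (Corollary~\ref{CorWork}). It also yields the conversion rate between arbitrary states in the limit of many copies (Theorem~\ref{TheRate}), a problem that had been solved for coherent targets only when both states are pure.

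Two further results show that the small amount of work is essential. Without it, no algorithm can decide whether $\rho\to\sigma$ is possible, even approximately (Theorem~\ref{TheUndec}). Nor can an exactly returned catalyst take its place, because thermal operations obey additional second laws that survive catalysis (Theorem~\ref{TheLaws}).

Section~\ref{SecResults} states the results and compares them with earlier work. Section~\ref{SecMain} proves Theorem~\ref{TheMain}, by constructing an explicit bath and showing that no bath does better. Section~\ref{SecRate} derives Corollary~\ref{CorWork} and Theorem~\ref{TheRate}. Sections~\ref{SecUndec} and~\ref{SecLaws}, which can be read independently, prove Theorems~\ref{TheUndec} and~\ref{TheLaws}. Section~\ref{SecConclusions} discusses what remains open.

\section{Main results and their context}
\label{SecResults}
We fix $0<\beta<\infty$ and use natural logarithms. A \emph{system} $S$ is a finite-dimensional Hilbert space with a Hamiltonian $H_S$, and its Gibbs state is $\gamma_S=e^{-\beta H_S}/\tr e^{-\beta H_S}$. Hamiltonians add under composition. For input and output systems $S,S'$ we write $\gamma,\gamma'$ for the Gibbs states.

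A thermal operation from $S$ to $S'$ is a channel~(\ref{eqTO}), where $B,B'$ are systems and $U:SB\to S'B'$ is a unitary with $U(H_S+H_B)=(H_{S'}+H_{B'})U$. If $S'=S$, then $B$ and $B'$ have equal partition functions at all temperatures, so we may take $B'=B$. A map $\Phi$ is covariant if $\Phi(e^{-iH_St}Xe^{iH_St})=e^{-iH_{S'}t}\Phi(X)e^{iH_{S'}t}$ for all $X$ and $t$. We call a covariant channel with $\Phi(\gamma)=\gamma'$ a \emph{CGP channel}. Every thermal operation is one. The \emph{distance} between states is $\frac12\|\cdot\|_1$, and the distance between channels is $\frac12\|\cdot\|_\diamond$.

A \emph{battery of charge $w\geq0$} is a system $J$ in an energy eigenstate $\eta=\kb00$ with $\bra0\gamma_J\ket0=e^{-\beta w}$. Its free energy exceeds the equilibrium value by $w$. For example, $b$ blank bits have charge $b\beta^{-1}\log2$. Batteries are discarded after use, so $w$ counts all the work that is invested.

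For $0<\lambda\leq1$, let $\mu_\lambda$ be the Marchenko--Pastur distribution,
\[
 d\mu_\lambda(t)=\frac{\sqrt{(t_+-t)(t-t_-)}}{2\pi\lambda t}\,dt\quad\mbox{on }[t_-,t_+],\qquad t_\pm=(1\pm\sqrt\lambda)^2,
\]
and set
\[
 m(\lambda):=\int\sqrt t\,d\mu_\lambda(t),\qquad \varepsilon(w):=1-m(e^{-\beta w})^2.
\]

\begin{theorem}
\label{TheMain}
Let $w\geq0$.
\begin{itemize}
\item[(i)] For every CGP channel $\Phi$ and every battery $\eta$ of charge $w$, there is a channel $\Phi'$ such that
\[
 (1-\varepsilon(w))\,\Phi+\varepsilon(w)\,\Phi'
\]
is a limit of channels $T(\,\cdot\otimes\eta)$ with $T$ a thermal operation. In particular, the distance from $\Phi$ to the set of these channels is at most $\varepsilon(w)$.
\item[(ii)] For every $\varepsilon<\varepsilon(w)$ there is a CGP channel whose distance from $T(\,\cdot\otimes\eta)$ exceeds $\varepsilon$, for every thermal operation $T$ and every state $\eta\leq e^{\beta w}\gamma_J$ of any system $J$.
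\end{itemize}
\end{theorem}

The optimal error satisfies
\begin{equation}
 \varepsilon(0)=1-\frac{64}{9\pi^2}\approx0.279,\qquad \varepsilon(w)<e^{-\beta w},\qquad \varepsilon(w)=\tfrac14e^{-\beta w}+O(e^{-2\beta w}).
 \label{eqEps}
\end{equation}
Thus ten blank bits implement any CGP channel, on a system of any size, with error below $10^{-3}$.

Alexander~\cite{Alexander} recently bounded the required work by $2\beta^{-1}\log d$ plus the spectral width of the Hamiltonian, where $d$ is the dimension, and showed that this order is attained at zero or extremely small error. By Theorem~\ref{TheMain}, both terms disappear at any fixed error. For vanishing Hamiltonians, a dimension-independent bound of order $\log(1/\varepsilon)$ on the \emph{net} work is due to Faist et al.~\cite{FDOR}. For general Hamiltonians, Faist, Berta and Brand\~ao~\cite{FBB} used a one-shot conditional erasure protocol to implement many copies of a covariant channel at the optimal work per copy, which is zero for CGP channels.

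The proof adapts ideas from operator space theory. Coupling a family of operators to a quasi-free system and controlling the moments is the method of Haagerup and Musat~\cite{HMKhintchine} for Khintchine inequalities. Our bath is a finite model of the generalized circular systems used by Pisier and Shlyakhtenko~\cite{PS}. The mean singular value of a Gaussian matrix, with limit $m(1)=8/(3\pi)$, also governs the rounding procedure of Bandeira, Kennedy and Singer~\cite{BKS}.

\begin{table}[t]
\centering
\caption{Criteria for state transitions under thermal operations.}
\label{TableLaws}
\begin{tabular}{|l|l|l|}
\hline
setting & states without coherence & arbitrary states\\
\hline\hline
one copy, unassisted & thermomajorization~\cite{HO} & undecidable (Theorem~\ref{TheUndec})\\
\hline
one copy, up to work $\beta^{-1}\log(1/\delta)$ & thermomajorization & semidefinite program (Corollary~\ref{CorWork})\\
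\hline
exact catalyst & R\'enyi divergences~\cite{Second} & new necessary conditions (Theorem~\ref{TheLaws})\\
\hline
correlated catalyst & free energy~\cite{Mueller} & free energy, if $\rho$ has the required coherent modes~\cite{ST}\\
\hline
many copies & free energy~\cite{BHORS} & free energy, symmetry and Fisher information (Theorem~\ref{TheRate})\\
\hline
\end{tabular}
\end{table}

The consequences for state transitions are collected in Table~\ref{TableLaws}. Given states $\rho$ of $S$ and $\sigma$ of $S'$, let $w_\varepsilon$ be the infimum of the charges of batteries $\eta$ for which a thermal operation maps $\rho\otimes\eta$ to within distance $\varepsilon$ of $\sigma$. We compare it with
\[
 s_\varepsilon:=\beta^{-1}\log\min\Big\{x\ \Big|\ \Phi\mbox{ a covariant channel},\ \Phi(\gamma)\leq x\gamma',\ \tfrac12\|\Phi(\rho)-\sigma\|_1\leq\varepsilon\Big\}.
\]
The minimum is a semidefinite program that involves only $S$ and $S'$. Both quantities are $+\infty$ if the constraints cannot be met.

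\begin{corollary}
\label{CorWork}
For all $\rho,\sigma$, all $\varepsilon\geq0$ and all $0<\delta<1$,
\[
 s_{\varepsilon+\delta}\leq w_{\varepsilon+\delta}\leq s_\varepsilon+\beta^{-1}\log(1/\delta).
\]
The same holds if the task, in both definitions, is to approximate a given channel.
\end{corollary}

For many copies, let $R_{\rm th}(\rho\to\sigma)$ be the supremum of all $r\geq0$ for which there are thermal operations $T_n$ with $\|T_n(\rho^{\otimes n})-\sigma^{\otimes\lfloor rn\rfloor}\|_1\to0$. No battery, clock or catalyst is supplied. Define $R_{\rm cov}$ in the same way with arbitrary covariant channels. We write $D(\rho\|\gamma)=\tr\rho(\log\rho-\log\gamma)$, which is $\beta$ times the excess free energy, and read fractions with denominator zero as $+\infty$.

\begin{theorem}
\label{TheRate}
For arbitrary Hamiltonians and arbitrary states,
\[
 R_{\rm th}(\rho\to\sigma)=\min\left\{\frac{D(\rho\|\gamma)}{D(\sigma\|\gamma')},\ R_{\rm cov}(\rho\to\sigma)\right\}.
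\]
\end{theorem}

Brand\~ao et al.~\cite{BHORS} obtained the first term as the rate when an external source of coherence is available. Without such a source, Yamanouchi and Shiraishi~\cite{YS} recently found the rate between pure states for commensurate energy gaps, and left mixed states and general Hamiltonians to future work.

The second term was computed in a recent preprint of Yamaguchi and Tajima, which our proofs do not use. Let $\mathsf G$ be the closure of the group $\{e^{-iH_St}\oplus e^{-iH_{S'}t}\}$, a torus, and let $X_1,X_2,\ldots$ be a basis of its Hermitian generators. For a state $\rho=\sum_kp_k\kb kk$ of either system, put
\[
 \mathcal F^q(\rho)_{ij}:=\sum_{k,l:\,p_k\neq p_l}\frac{(p_k-p_l)^2}{qp_k+(1-q)p_l}\bra lX_i\ket k\bra kX_j\ket l.
\]
\begin{lemma}[Covariant rate~{\cite[Theorem 1]{YT}}]
If every element of $\mathsf G$ that fixes $\rho$ also fixes $\sigma$, then $R_{\rm cov}(\rho\to\sigma)$ is the supremum of all $r\geq0$ such that $\mathcal F^q(\rho)\geq r\mathcal F^q(\sigma)$ for all $q\in[\frac12,1)$. Otherwise it is zero.
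\end{lemma}

Theorem~\ref{TheRate} is therefore a single-letter formula. If all energy gaps are commensurate, the Hamiltonian is the only generator needed. Provided that every period of $\rho$ is a period of $\sigma$, the formula then reads
\[
 R_{\rm th}(\rho\to\sigma)=\min\left\{\frac{D(\rho\|\gamma)}{D(\sigma\|\gamma')},\ \inf_{1/2\leq q<1}\frac{\mathcal F^q(\rho)}{\mathcal F^q(\sigma)}\right\}.
\]

One might hope to remove the slack in Corollary~\ref{CorWork} by finding the correct quantum version of thermomajorization. No computable criterion of this kind exists. Let $S_n$ be the $n$-level system with energies $E_j=2^{-j}$, $j=1,\ldots,n$.

\begin{theorem}
\label{TheUndec}
There is a constant $\varepsilon_0>0$ such that no algorithm, given $n$ and states $\rho,\sigma$ of $S_n$ with algebraic entries, distinguishes the following two cases:
\begin{itemize}
\item[(a)] some thermal operation maps $\rho$ exactly to $\sigma$;
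\item[(b)] $\|T(\rho)-\sigma\|_1\geq\varepsilon_0$ for every thermal operation $T$.
\end{itemize}
This remains true if $\rho$ is pure and a CGP channel mapping $\rho$ to $\sigma$ is supplied.
\end{theorem}

The proof is a reduction from $\mathsf{MIP}^*=\mathsf{RE}$~\cite{MIP,Dong}. It uses the matrices of unitary moments, which were related to Connes' embedding problem in~\cite{DJ} and to factorizable channels in~\cite{HMFact,MR}.

Finally we consider the analogue of trumping, $\rho\otimes\chi\to\sigma\otimes\chi$, where the catalyst $\chi$ may be any state of any system. For complex $z$ with ${\rm Re}\,z>0$, define
\[
 Q_z(\rho):=\tr\big|\rho^{1/2}\gamma^z\rho^{1/2}\big|^\alpha,\qquad\alpha:=\frac1{1+{\rm Re}\,z}.
\]

\begin{theorem}
\label{TheLaws}
If a limit of thermal operations maps $\rho\otimes\chi$ to $\sigma\otimes\chi$ for some $\chi$, or $\rho^{\otimes n}$ to $\sigma^{\otimes n}$ for some $n$, then
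\begin{equation}
 Q_z(\rho)\leq Q_z(\sigma)\qquad\mbox{whenever }{\rm Re}\,z>0.
 \label{eqLaws}
\end{equation}
There are qutrit states that violate~(\ref{eqLaws}) although a CGP channel maps $\rho$ to $\sigma$.
\end{theorem}

For real $z$, the quantity $(\alpha-1)^{-1}\log Q_z$ is the sandwiched R\'enyi divergence~\cite{MDSFT,WWY}. The new conditions are those with non-real $z$. Unlike the laws of~\cite{Second,LJR,GourEtAl}, they cannot be derived from Gibbs preservation and covariance. Our qutrit example exploits the same kind of obstruction as the one of Ding, Ding and Hu~\cite{Ding}. Since $Q_z$ is continuous, the theorem shows that a whole neighborhood of its target is out of reach of all exact catalysts.

\section{Proof of Theorem~\ref{TheMain}}
\label{SecMain}
We use two standard descriptions of $\mu_\lambda$, see~\cite{MS}. Its moments are the Narayana polynomials
\begin{equation}
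 M_k:=\int t^k\,d\mu_\lambda(t)=\sum_\pi\lambda^{e(\pi)},
 \label{eqMoments}
\end{equation}
where $\pi$ runs over the non-crossing pairings of $\{1,\ldots,2k\}$ and $e(\pi)$ counts the pairs whose smaller element is even. Moreover, for $x>0$,
\begin{equation}
 v_0:=\int\frac t{x+t}\,d\mu_\lambda(t)\qquad\mbox{satisfies}\qquad xv_0=(1-v_0)(1-\lambda v_0).
 \label{eqStieltjes}
\end{equation}
Since $M_1=1$ and $M_2=1+\lambda$, H\"older's inequality gives $m(\lambda)^2\geq1/(1+\lambda)$. Direct integration gives $m(1)=8/(3\pi)$, and expanding $\sqrt t$ around $t=1$ gives $m(\lambda)=1-\lambda/8+O(\lambda^2)$. This proves~(\ref{eqEps}).

Each part of the theorem rests on one lemma. For part (i), we pair every Kraus operator with bath qubits that absorb or supply exactly the energy it needs. The resulting operator $W$ conserves energy. Trace preservation makes it an isometry on average, while Gibbs preservation bounds the fluctuations of $W^\dagger W$. We then use the unitary in the polar decomposition of $W$.

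\begin{lemma}
\label{LemBath}
Let $\Psi$ be a covariant completely positive map from $S$ to $S'$. Suppose that $P:=\Psi^*(\one)$ is a projector and that $\Psi(\gamma)=\lambda\gamma'$ with $0<\lambda\leq1$. Then there is a limit $T$ of thermal operations such that
\[
 X\mapsto T(PXP)-m(\lambda)^2\,\Psi(X)
\]
is completely positive.
\end{lemma}
\begin{IEEEproof}
It suffices to treat the case $S'=S$. In general, apply that case to the map $X\mapsto\gamma\otimes\Psi(\tr_{S'}X)$ on $SS'$, prepare $S'$ in the state $\gamma'$ beforehand, and discard $S$ afterwards.

By covariance, $\Psi$ has finitely many Kraus operators $K_a$ with $[H_S,K_a]=\omega_aK_a$ for real numbers $\omega_a$, see e.g.~\cite{MarvianSpekkens}. Then $K_a\gamma=e^{\beta\omega_a}\gamma K_a$, so the hypotheses become
\begin{equation}
 \sum_aK_a^\dagger K_a=P,\qquad\sum_ae^{\beta\omega_a}K_aK_a^\dagger=\lambda\one,\qquad K_aP=K_a.
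 \label{eqKraus}
\end{equation}

\emph{The bath.} Fix an integer $N$, and call the pairs $(a,j)$ with $1\leq j\leq N$ \emph{letters}. For each letter, the bath contains a qubit with Hamiltonian $\omega_a\kb11$. On this qubit we define $g_{aj}:=(1+e^{\beta\omega_a})^{1/2}\kb01$. With $\langle\cdot\rangle$ denoting the Gibbs expectation,
\[
 \langle g_{aj}\rangle=0,\qquad\langle g_{aj}^\dagger g_{aj}\rangle=1,\qquad\langle g_{aj}g_{aj}^\dagger\rangle=e^{\beta\omega_a}.
\]
The free group on the letters is residually finite, so it has a finite quotient in which no nontrivial reduced word of length at most $N$ becomes trivial. The bath also contains the regular representation of this quotient, with Hamiltonian zero. Let $u_{aj}$ be the unitary that represents the letter $(a,j)$. A word of length at most $N$ in these unitaries and their inverses has expectation one if it cancels in the free group, and zero otherwise. Set
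\[
 G_a:=\frac1{\sqrt N}\sum_{j=1}^Ng_{aj}\otimes u_{aj},\qquad W:=\sum_aK_a\otimes G_a.
\]
Since $[H_B,G_a]=-\omega_aG_a$, the operator $W$ commutes with $H_S+H_B$. Taking a polar decomposition in each energy eigenspace gives $W=U|W|$ with an energy-conserving unitary $U$. Let $T_N$ be the corresponding thermal operation, and write $\E(Y):=\tr_B[(\one\otimes\gamma_B)Y]$.

\emph{Moments.} We claim that
\begin{equation}
 \lim_{N\to\infty}\big\langle G_{a_1}^\dagger G_{a_2}\cdots G_{a_{2k-1}}^\dagger G_{a_{2k}}\big\rangle=\sum_\pi\prod_{\{i<l\}\in\pi}\delta_{a_ia_l}\,\theta_i,
 \label{eqWick}
\end{equation}
where $\pi$ runs over non-crossing pairings, $\theta_i=1$ for odd $i$, and $\theta_i=e^{\beta\omega_{a_i}}$ for even $i$. To see this, expand the expectation as $N^{-k}$ times a sum over words, whose terms are bounded independently of $N$. A word cancels in the free group if and only if its letters are matched by a non-crossing pairing. Such a pairing automatically joins odd to even positions. Only $O(N^{k-1})$ words have fewer than $k$ distinct letters, so these are negligible. Every other cancelling word determines its pairing, and each pairing compatible with $a_1,\ldots,a_{2k}$ comes from $N^k(1-o(1))$ such words. In these words different pairs act on different qubits, so the expectation factorizes. This proves~(\ref{eqWick}).

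It follows that, for $k\geq1$,
\begin{equation}
 \E\big(G_a^\dagger W(W^\dagger W)^{k-1}\big)\to M_kK_a,\qquad\E\big((W^\dagger W)^k\big)\to M_kP.
 \label{eqLimits}
\end{equation}
For the first limit, insert~(\ref{eqWick}) and fix $\pi$. As long as more than one pair remains, there is a pair of neighboring positions that does not contain position $1$. Sum over its index and remove it; this preserves the parities of the other positions. By~(\ref{eqKraus}), a pair starting at an even position contributes the factor $\lambda$. A pair starting at an odd position contributes $P$, which is absorbed by the Kraus operator to its left. What remains at the end is $\lambda^{e(\pi)}K_a$, and~(\ref{eqMoments}) gives the first limit. The second follows on multiplying by $K_a^\dagger$ and summing over $a$.

\emph{Kraus operators of $T_N$.} Let $\Gamma$ be a purification of $\gamma_B$. The vectors $G_a\Gamma$ are orthonormal, because $\langle G_a^\dagger G_b\rangle=\delta_{ab}$. Extending them to a basis shows that the operators $L_a:=\E(G_a^\dagger U)$ are part of a Kraus representation of $T_N$.

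Fix a unit vector $v$ in the range of $P$, and let $\nu_N$ be the spectral distribution of $W^\dagger W$ in the vector $v\otimes\Gamma$. By~(\ref{eqLimits}), its moments converge to those of the compactly supported measure $\mu_\lambda$. Hence the integrals of all continuous functions of polynomial growth converge as well. For a real polynomial $f$ we have $U-Wf(W^\dagger W)=U(\one-|W|f(W^\dagger W))$, so
\[
 \big\|L_av-\E\big(G_a^\dagger Wf(W^\dagger W)\big)v\big\|^2\leq\int\big(1-\sqrt t f(t)\big)^2d\nu_N\ \longrightarrow\ \delta_f^2:=\int\big(1-\sqrt t f(t)\big)^2d\mu_\lambda.
\]
By~(\ref{eqLimits}), $\E(G_a^\dagger Wf(W^\dagger W))$ converges to $K_a\int tf(t)\,d\mu_\lambda$. By the Cauchy--Schwarz inequality, this integral differs from $m(\lambda)$ by at most $\delta_f$. The measure $\mu_\lambda$ has no atom at zero, and polynomials are dense in $L^2(t\,d\mu_\lambda)$, which contains $t^{-1/2}$. Thus $\delta_f$ can be made arbitrarily small, and we conclude that $L_aP\to m(\lambda)K_a$.

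The maps $X\mapsto T_N(PXP)-\sum_aL_aPXPL_a^\dagger$ are completely positive. Therefore any limit point $T$ of the channels $T_N$ has the required property.
\end{IEEEproof}

For part (ii), we need to bound the trace norm of $W$ when the Kraus operators are large random matrices and the bath is arbitrary. In the limit, the Kraus operators become $*$-free standard circular elements $c_1,\ldots,c_N$ in a C$^*$-algebra with tracial state $\varphi$. We use the following standard fact~\cite{HRS,MS}. Let $Z$ be a self-adjoint linear combination of the $c_a$ and $c_a^\dagger$ with matrix coefficients, and put $\E:=\varphi\otimes\id$. Then for ${\rm Im}\,\zeta>0$, the matrix $\mathcal G:=\E[(\zeta-Z)^{-1}]$ satisfies
\begin{equation}
 \mathcal G^{-1}=\zeta-\E[Z\mathcal GZ].
 \label{eqDyson}
\end{equation}

\begin{lemma}
\label{LemFree}
Let $\mathcal B$ be a finite-dimensional C$^*$-algebra with a faithful tracial state $\tau$, and let $\Pi\in\mathcal B$ be a projector with $\tau(\Pi)=\lambda>0$. Suppose that $G_1,\ldots,G_N\in\mathcal B$ satisfy $G_a\Pi=G_a$ and $\sum_a\tau(G_a^\dagger G_a)=\lambda s$. Then $W:=\sum_ac_a\otimes G_a$ satisfies
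\[
 (\varphi\otimes\tau)|W|\leq\lambda\,m(\lambda)\sqrt s.
\]
\end{lemma}
\begin{IEEEproof}
By scaling we may assume $s=1$. Fix $x>0$ and define the positive invertible elements
\[
 A:=\E\big[x(x+W^\dagger W)^{-1}\big],\qquad A':=\E\big[x(x+WW^\dagger)^{-1}\big].
\]
Apply~(\ref{eqDyson}) to $Z=\left(\begin{smallmatrix}0&W\\W^\dagger&0\end{smallmatrix}\right)$ and $\zeta=i\sqrt x$. Odd functions of $Z$ have expectation zero, so $\mathcal G=-ix^{-1/2}(A'\oplus A)$. We obtain
\begin{equation}
 \sum_aG_a^\dagger A'G_a=x(A^{-1}-\one),\qquad\sum_aG_aAG_a^\dagger=x(A'^{-1}-\one).
 \label{eqAA}
\end{equation}
Since $W^\dagger W$ and $WW^\dagger$ have the same distribution under a trace, we can define $v$ by
\[
 \lambda v:=(\varphi\otimes\tau)\big[W^\dagger W(x+W^\dagger W)^{-1}\big]=\tau(\one-A)=\tau(\one-A').
\]
The element $\one-A$ is nonzero and supported in $\Pi$, and $A$ is invertible, so $0<v<1$.

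Consider $h(\theta):=\sum_a\tau(A^\theta G_a^\dagger A'^\theta G_a)$. The spectral decompositions of $A$ and $A'$ show that $h$ is a sum of exponentials with non-negative coefficients. Hence $\log h$ is convex, and
\begin{equation}
 \log h(1)-\log h(0)\leq h'(1)/h(1).
 \label{eqConvex}
\end{equation}
We have $h(0)=\lambda$, while~(\ref{eqAA}) gives $h(1)=x\lambda v$ and
\[
 h'(1)=x\,\tau\big((\one-A)\log A\big)+x\,\tau\big((\one-A')\log A'\big).
\]
The function $(1-t)\log t$ is concave. Apply Jensen's inequality to the first term with the state $\tau/\lambda$ on $\Pi\mathcal B\Pi$, and to the second with the state $\tau$. This yields
\[
 h'(1)\leq x\lambda v\big(\log(1-v)+\log(1-\lambda v)\big).
\]
Now~(\ref{eqConvex}) gives $xv\leq(1-v)(1-\lambda v)$. On $[0,1]$ the left side increases with $v$ and the right side decreases, so $v\leq v_0$ by~(\ref{eqStieltjes}). In other words,
\[
 (\varphi\otimes\tau)\frac{W^\dagger W}{x+W^\dagger W}\leq\lambda\int\frac t{x+t}\,d\mu_\lambda(t)\qquad\mbox{for all }x>0.
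\]
The claim follows by integration, since $\sqrt t=\frac1\pi\int_0^\infty\frac t{x+t}\frac{dx}{\sqrt x}$.
\end{IEEEproof}

Both parts of the theorem can now be deduced.

\begin{IEEEproof}[Proof of Theorem~\ref{TheMain}]
Put $\lambda=e^{-\beta w}$. For (i), apply Lemma~\ref{LemBath} to the map $\Psi(X):=\Phi(\bra0X\ket0_J)$ from $SJ$ to $S'$. Here $P=\one\otimes\eta$ and $\Psi(\gamma\otimes\gamma_J)=\lambda\gamma'$. The map $T(\,\cdot\otimes\eta)-m(\lambda)^2\Phi$ is completely positive and multiplies traces by $\varepsilon(w)$, so it is $\varepsilon(w)$ times a channel.

For (ii), fix $N$ and let $X_1,\ldots,X_N$ be $d\times d$ matrices with independent centered complex Gaussian entries of variance $1/d$. Write $\tr_d$ for the normalized trace. As $d\to\infty$, almost surely all $*$-moments of the $X_a$ converge to those of the $c_a$, and the norms of $\sum_aX_a^\dagger X_a$ and $\sum_aX_aX_a^\dagger$ converge to $(\sqrt N+1)^2$~\cite{MS,HT}. Fix a realization with these properties and set $\kappa:=(\sqrt N+2)^2$. For large $d$, the matrices $L:=\one-\kappa^{-1}\sum_aX_a^\dagger X_a$ and $L':=\one-\kappa^{-1}\sum_aX_aX_a^\dagger$ are positive definite and have equal traces. Hence
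\[
 \Phi_d(Y):=\kappa^{-1}\sum_aX_aYX_a^\dagger+\frac{\tr(LY)}{\tr L}\,L'
\]
is a unital channel. It is a CGP channel on $S=\C^d$ with $H_S=0$.

Let $\Lambda=T(\,\cdot\otimes\eta)$ be any channel as in the statement. Below, $o(1)$ refers to $d\to\infty$ and is uniform in $\Lambda$. Combining $J$ and the bath into one system $E$, we can write
\[
 \Lambda(Y)=\tr_E[U(Y\otimes\xi)U^\dagger],\qquad\lambda\xi\leq\gamma_E,\qquad U\in\C^{d\times d}\otimes\mathcal B,
\]
where $\mathcal B$ is the commutant of $H_E$. On $\mathcal B$, the Gibbs state is a faithful tracial state $\tau$. Thus there is $b\in\mathcal B$ with $0\leq b\leq\one$ and $\lambda\tr(\xi y)=\tau(by)$ for all $y\in\mathcal B$. We may replace $b$ by a projector $\Pi$ after enlarging $\mathcal B$. Indeed, let $b=\sum_jb_je_j$ be the spectral decomposition, and take a finite probability space with indicator functions $f_j$ of mean $b_j$. Tensor $\mathcal B$ with the functions on this space and set $\Pi:=\sum_je_j\otimes f_j$. Then $\tau(\Pi y)=\tau(by)$ for $y$ in the original algebra, and in particular $\tau(\Pi)=\lambda$.

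Let $\Omega$ be the maximally entangled unit vector and $x_a:=(X_a\otimes\one)\Omega$. The Gram matrix of the $x_a$ tends to the identity. So the projector $P_d$ onto their span equals $\sum_a\kb{x_a}{x_a}+o(1)$ in norm. The target channel satisfies
\begin{equation}
 \tr\big[P_d\,(\Phi_d\otimes\id)(\kb\Omega\Omega)\big]\geq N/\kappa-o(1).
 \label{eqTest}
\end{equation}
For $\Lambda$, the same probability is $s+o(1)$, where
\[
 s:=\sum_a\bra{x_a}(\Lambda\otimes\id)(\kb\Omega\Omega)\ket{x_a}=\sum_a\tr(\xi F_a^\dagger F_a),\qquad F_a:=(\tr_d\otimes\id)\big[(X_a^\dagger\otimes\one)U\big].
\]
Set $G_a:=F_a\Pi$ and $W_d:=\sum_aX_a\otimes G_a$. Since $U$ is unitary,
\begin{equation}
 \lambda s=\sum_a\tau(G_a^\dagger G_a)=(\tr_d\otimes\tau)(W_d^\dagger U)\leq(\tr_d\otimes\tau)|W_d|.
 \label{eqDuality}
\end{equation}

We have $\|G_a\|\leq\|X_a\|\leq\sqrt\kappa$, however large the bath is. Each moment of $W_d^\dagger W_d$ is a sum of a fixed number of terms, each the product of a $*$-moment of the $X_a$ and a $*$-moment of the $G_a$. It therefore differs by $o(1)$ from the corresponding moment of $W^\dagger W$, where $W=\sum_ac_a\otimes G_a$. Both $W_d$ and $W$ have norm at most $N\kappa$. Uniform approximation of the square root by polynomials thus gives $(\tr_d\otimes\tau)|W_d|=(\varphi\otimes\tau)|W|+o(1)$.

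By~(\ref{eqDuality}) and Lemma~\ref{LemFree}, $s\leq m(\lambda)\sqrt s+o(1)$, and hence $s\leq m(\lambda)^2+o(1)$. Comparison with~(\ref{eqTest}) gives
\[
 \tfrac12\|\Phi_d-\Lambda\|_\diamond\geq N/\kappa-m(\lambda)^2-o(1).
\]
This exceeds $\varepsilon$ if we choose first $N$ and then $d$ large enough.
\end{IEEEproof}

\section{Proofs of Corollary~\ref{CorWork} and Theorem~\ref{TheRate}}
\label{SecRate}
Both proofs use a standard completion. Let $\Psi$ be covariant, completely positive and trace non-increasing, with $\Psi(\gamma)\leq\gamma'$ and $\tr\Psi(\gamma)<1$. Then
\begin{equation}
 \widehat\Psi(X):=\Psi(X)+\big(\tr X-\tr\Psi(X)\big)\frac{\gamma'-\Psi(\gamma)}{1-\tr\Psi(\gamma)}
 \label{eqComplete}
\end{equation}
is a CGP channel.

\begin{IEEEproof}[Proof of Corollary~\ref{CorWork}]
If $T$ is a thermal operation and $\eta$ has charge $w$, then $\Phi=T(\,\cdot\otimes\eta)$ is covariant and $\Phi(\gamma)\leq e^{\beta w}\gamma'$. This is the lower bound.

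Conversely, let $\Phi$ attain $s:=s_\varepsilon<\infty$. If $s=0$, then $\Phi$ is a CGP channel. Otherwise, take a battery $\eta$ of charge $s$ and apply~(\ref{eqComplete}) to $\Psi(X)=\Phi(\bra0X\ket0_J)$. The result is a CGP channel with $\widehat\Psi(\,\cdot\otimes\eta)=\Phi$. In either case, by Theorem~\ref{TheMain} and~(\ref{eqEps}), a further battery of charge $\beta^{-1}\log(1/\delta)$ implements the CGP channel with error less than $\delta$. Charges add, so the triangle inequality gives the upper bound, for states and channels alike.
\end{IEEEproof}

To prove Theorem~\ref{TheRate}, we turn an arbitrary covariant protocol into a Gibbs-preserving one. A random permutation of the outputs suffices to control the image of the Gibbs state.

\begin{IEEEproof}[Proof of Theorem~\ref{TheRate}]
If $\sigma=\gamma'$, both sides are infinite, so assume $\sigma\neq\gamma'$. Write $\ell=\lfloor rn\rfloor$. Thermal operations are covariant, so $R_{\rm th}\leq R_{\rm cov}$. If they achieve the rate $r$, then data processing and Fannes' inequality give $nD(\rho\|\gamma)\geq\ell D(\sigma\|\gamma')-o(n)$. This proves the upper bound.

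Now let $r>0$ be smaller than both terms of the minimum, and choose $\delta>0$ with
\begin{equation}
 D(\rho\|\gamma)-2\delta>r\big(D(\sigma\|\gamma')+2\delta\big).
 \label{eqGap}
\end{equation}
Take covariant channels $\Lambda_n$ with $\|\Lambda_n(\rho^{\otimes n})-\sigma^{\otimes\ell}\|_1\to0$. After composing them with a uniformly random permutation, we may assume that all their outputs commute with permutations.

By Schur--Weyl duality, the space of $n$ copies is $\bigoplus_Y\mathcal U_Y\otimes\mathcal V_Y$. Here the $\mathcal V_Y$ are inequivalent irreducible representations of the symmetric group, and $\sum_Y\dim\mathcal U_Y$ is polynomially bounded in $n$. Let $\Pi_n$ be the product of the projector onto the summands with $|\log\dim\mathcal V_Y+n\tr\rho\log\rho|\leq n\delta$ and the spectral projector for $|\log\gamma^{\otimes n}-n\tr\rho\log\gamma|\leq n\delta$. These two projectors commute with each other and with the Hamiltonian. Both have probability tending to one in the state $\rho^{\otimes n}$, the first by spectrum estimation~\cite{KW,HM} and the second by the law of large numbers. Counting dimensions gives
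\begin{equation}
 \lambda_n:=\tr(\Pi_n\gamma^{\otimes n})\leq{\rm poly}(n)\,e^{-n(D(\rho\|\gamma)-2\delta)}.
 \label{eqIn}
\end{equation}

Define $\Pi'_\ell$ in the same way from $\sigma$ and $\gamma'$. A positive operator $X$ on $\ell$ copies that commutes with permutations has the form $\bigoplus_YX_Y\otimes\one$, with $\|X_Y\|\leq\tr X/\dim\mathcal V_Y$. Consequently
\begin{equation}
 \Pi'_\ell X\Pi'_\ell\leq(\tr X)\,e^{\ell(\tr\sigma\log\sigma+\delta)}\,\Pi'_\ell\leq(\tr X)\,e^{\ell(D(\sigma\|\gamma')+2\delta)}\,\gamma'^{\otimes\ell}.
 \label{eqOut}
\end{equation}
The map $\Psi_n(X):=\Pi'_\ell\Lambda_n(\Pi_nX\Pi_n)\Pi'_\ell$ is covariant and trace non-increasing. By~(\ref{eqGap})--(\ref{eqOut}), it satisfies $\Psi_n(\gamma^{\otimes n})\leq\frac12\gamma'^{\otimes\ell}$ for large $n$. By the gentle measurement lemma, $\|\Psi_n(\rho^{\otimes n})-\sigma^{\otimes\ell}\|_1\to0$. Hence the CGP channels $\widehat\Psi_n$ from~(\ref{eqComplete}) achieve the rate $r$.

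It remains to implement them without a battery. Let $J$ consist of $k=\lceil\sqrt n\rceil$ further input copies, and apply Lemma~\ref{LemBath} to
\[
 X\mapsto\widehat\Psi_n\big(\tr_J[PXP]\big),\qquad P:=\one\otimes\Pi_k,
\]
for which $\lambda=\lambda_k$. We obtain limits $T_n$ of thermal operations with
\[
 T_n\big(P\rho^{\otimes(n+k)}P\big)\geq m(\lambda_k)^2\,\tr(\Pi_k\rho^{\otimes k})\,\widehat\Psi_n(\rho^{\otimes n}).
\]
The left side has trace at most one, and the scalar factor on the right tends to one because $\lambda_k\to0$. Using gentle measurement again, we get $\|T_n(\rho^{\otimes(n+k)})-\sigma^{\otimes\ell}\|_1\to0$. Replace $T_n$ by a thermal operation within distance $1/n$. Since $k=o(n)$, every rate below $r$ is achieved.
\end{IEEEproof}

\section{Proof of Theorem~\ref{TheUndec}}
\label{SecUndec}
A \emph{correlation matrix} is a positive semidefinite matrix with unit diagonal. Let $\mathcal C_n$ be the set of correlation matrices of the form $C_{ij}=\tau(U_j^\dagger U_i)$, where $U_1,\ldots,U_n$ are unitaries in a finite-dimensional C$^*$-algebra with a faithful tracial state $\tau$. Direct sums show that $\mathcal C_n$ is convex. It contains the set $\mathcal D_n$ of Hermitian matrices with unit diagonal whose other entries have modulus at most $1/n^2$. Indeed, such a matrix is an average of correlation matrices with at most one nonzero off-diagonal pair, and these are realized by random phases.

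Given a probability vector $p$ without zeros, let $\psi$ be the pure state of $S_n$ with amplitudes $\sqrt{p_i}$. For a correlation matrix $C$, let $\sigma_C$ be the state with entries $\sqrt{p_ip_j}\,C_{ij}$. Entrywise multiplication by $C$ is a CGP channel that maps $\psi$ to $\sigma_C$.

\begin{lemma}
\label{LemCorr}
If $C\in\mathcal C_n$, then a thermal operation maps $\psi$ to $\sigma_C$. Conversely, for every thermal operation $T$ there is $C'\in\mathcal C_n$ such that $\|\sigma_{C'}-\sigma_C\|_1\leq2\|T(\psi)-\sigma_C\|_1$ for all correlation matrices $C$.
\end{lemma}
\begin{IEEEproof}
A faithful tracial state on a direct sum of matrix algebras has an invertible central density matrix. This is the Gibbs state of a Hamiltonian that commutes with all $U_i$. The unitary $\sum_i\kb ii\otimes U_i$ then conserves energy and produces $\sigma_C$.

Conversely, let $U=\sum_{i,k}\kb ik\otimes U_{ik}$ conserve energy, so that $[H_B,U_{ik}]=(E_k-E_i)U_{ik}$. In
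\[
 T(\psi)_{ij}=\sum_{k,l}\sqrt{p_kp_l}\,\tr(U_{ik}\gamma_BU_{jl}^\dagger),
\]
only terms with $E_k-E_l=E_i-E_j$ contribute. For $i\neq j$, our choice of energies forces $(k,l)=(i,j)$. The $U_{ii}$ are contractions in the commutant of $H_B$, on which the Gibbs state is a trace $\tau$. Thus $T(\psi)_{ij}=\sqrt{p_ip_j}\,\tau(U_{jj}^\dagger U_{ii})$ for $i\neq j$.

A contraction with polar decomposition $VA$ is the average of the unitaries $V(A\pm i\sqrt{\one-A^2})$. Choosing the signs independently for the different $U_{ii}$ and averaging gives $C'\in\mathcal C_n$ such that $\sigma_{C'}$ and $T(\psi)$ agree off the diagonal. So $\sigma_{C'}-\sigma_C$ is the off-diagonal part of $T(\psi)-\sigma_C$, and deleting the diagonal at most doubles the trace norm.
\end{IEEEproof}

A \emph{game} with $k$ answers consists of disjoint finite question sets $\mathcal Q_1,\mathcal Q_2$, a rational distribution $\pi$ on $\mathcal Q_1\times\mathcal Q_2$, and a predicate $V(a,b|q,q')\in\{0,1\}$ for $a,b\in\{1,\ldots,k\}$. Its value on maximally entangled states is
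\[
 \val:=\sup\sum_{q,q'}\pi(q,q')\sum_{a,b}V(a,b|q,q')\,\tau(P^q_aP^{q'}_b),
\]
where the supremum is over projective measurements $(P^q_a)_a$ in finite-dimensional C$^*$-algebras with a tracial state. We use $\mathsf{MIP}^*=\mathsf{RE}$~\cite{MIP} in its version with answers of constant length.

\begin{lemma}[\cite{MIP,Dong}]
\label{LemMIP}
There are constants $k$ and $\Delta>0$, and an algorithm that maps each Turing machine to a game with $k$ answers, such that $\val=1$ if the machine halts and $\val\leq1-\Delta$ otherwise.
\end{lemma}

Take such a game and delete all questions of probability zero. For $q\in\mathcal Q_1\cup\mathcal Q_2$, let $\pi_q$ be half the marginal probability of $q$, so that $\sum_q\pi_q=1$. We use one energy level with label $0$, and two levels with labels $qa$ and $\overline{qa}$ for each question $q$ and answer $a$. Their weights are
\[
 p_0=\frac12,\qquad p_{qa}=p_{\overline{qa}}=\frac{\pi_q}{4k}.
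\]
Write a correlation matrix as a Gram matrix, $C_{ij}=\langle v_j,v_i\rangle$, put $y_{qa}:=(v_0-v_{qa})/2$, and define
\begin{align*}
 e_q(C)&:=\sum_a\big\|v_{\overline{qa}}-v_0-(i-1)y_{qa}\big\|^2+\Big\|\sum_ay_{qa}-v_0\Big\|^2,\qquad e(C):=\sum_q\pi_qe_q(C),\\
 g(C)&:={\rm Re}\sum_{q,q'}\pi(q,q')\sum_{a,b}V(a,b|q,q')\langle y_{qa},y_{q'b}\rangle.
\end{align*}
These are real-linear functions of $C$ with rational coefficients. The penalty $e$ forces the $y_{qa}$ to be projective measurements. Encoding projectors by linear relations among unitaries follows~\cite{MR}, and the rounding step below is of a standard kind, cf.~\cite{KPS}. The weights $p$ make all estimates independent of the number of questions.

\begin{lemma}
\label{LemGame}
There is a constant $c\geq1$, depending only on $k$, with the following properties.
\begin{itemize}
\item[(i)] For correlation matrices $C,C'$, both $|e(C)-e(C')|$ and $|g(C)-g(C')|$ are at most $c\|\sigma_C-\sigma_{C'}\|_1$.
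\item[(ii)] There are $C\in\mathcal C_n$ with $e(C)=0$ and $g(C)$ arbitrarily close to $\val$.
\item[(iii)] Every $C\in\mathcal C_n$ satisfies $g(C)\leq\val+c\,e(C)^{1/4}$.
\end{itemize}
\end{lemma}
\begin{IEEEproof}
All implied constants depend only on $k$.

(i) Both functions are sums of $O(1)$ terms ${\rm Re}\sum_{i,j}\nu_{ij}b_{ij}C_{ij}$. In each term, $|b_{ij}|=O(1)$, and $\nu$ is a probability distribution whose two marginals are bounded by $8kp$. By the Cauchy--Schwarz inequality, the matrix with entries $\nu_{ij}b_{ij}/\sqrt{p_ip_j}$ has operator norm at most $8k\max|b_{ij}|$. Pairing it with $\sigma_C-\sigma_{C'}$ proves the claim.

(ii) Given projective measurements, take $U_0=\one$, $U_{qa}=\one-2P^q_a$ and $U_{\overline{qa}}=\one+(i-1)P^q_a$.

(iii) The vectors $v_i$ are now unitaries $U_i$, with norm $\|X\|_2=\tau(X^\dagger X)^{1/2}$. After multiplying all of them by $U_0^\dagger$, we may assume $U_0=\one$. Fix $q$ and put $\delta:=e_q(C)^{1/2}$, which is $O(1)$.

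The operator $Y:=\one+(i-1)y_{qa}$ is within $\delta$ of a unitary, and $Y^\dagger Y=\one+{\rm Im}\,U_{qa}$. Hence $\|{\rm Im}\,U_{qa}\|_2=O(\delta)$. Let $R_a$ be the spectral projector of $U_{qa}$ for the open left half-plane, and let $R:=\sum_aR_a$. Then $\|y_{qa}-R_a\|_2=O(\delta)$ and $\|R-\one\|_2=O(\delta)$, so
\[
 \sum_{a\neq b}\|R_aR_b\|_2^2=\tau\big(R(R-\one)\big)=O(\delta).
\]
It follows that $Z:=\sum_aaR_a$ satisfies $\|(Z-a)R_a\|_2=O(\sqrt\delta)$. Assign each eigenvalue of $Z$ to a nearest element of $\{1,\ldots,k\}$, and let $(P^q_a)_a$ be the resulting projective measurement. On the range of $\one-P^q_a$ we have $|Z-a|\geq\frac12$, so $\|(\one-P^q_a)R_a\|_2=O(\sqrt\delta)$. The identity
\[
 P^q_a-R_a=P^q_a(\one-R)+\sum_{b\neq a}P^q_a(\one-P^q_b)R_b-(\one-P^q_a)R_a
\]
now gives $\|y_{qa}-P^q_a\|_2=O(e_q(C)^{1/4})$. Substituting this into $g$ and using the concavity of the fourth root proves (iii).
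\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{TheUndec}]
Choose a rational $\theta\in(0,1)$ with $2\theta+c(2\theta)^{1/4}<\Delta$ and a rational $t\in(0,\theta/(4c)]$, and set $\varepsilon_0:=\theta/(2c)$. Given a Turing machine, compute the game of Lemma~\ref{LemMIP}. Then list all correlation matrices $C$ with
\[
 e(C)\leq\theta,\qquad g(C)\geq1-\theta
\]
whose off-diagonal entries have real and imaginary parts in $(t/n^2)\mathbb Z$. This list is finite and computable.

Suppose that the machine halts. By Lemma~\ref{LemGame}(ii), there is $C^*\in\mathcal C_n$ with $e(C^*)=0$ and $g(C^*)\geq1-\theta/2$. The set $(1-t)C^*+t\mathcal D_n$ lies in $\mathcal C_n$ and contains a matrix $C$ on the grid. Since $\|\sigma_C-\sigma_{C^*}\|_1\leq2t$, Lemma~\ref{LemGame}(i) shows that $C$ is on the list. By Lemma~\ref{LemCorr}, the pair $(\psi,\sigma_C)$ is in case (a).

Suppose that the machine does not halt. Then $(\psi,\sigma_C)$ is in case (b) for every $C$ on the list. Otherwise, Lemmas~\ref{LemCorr} and~\ref{LemGame}(i) would give $C'\in\mathcal C_n$ with $e(C')\leq2\theta$ and $g(C')\geq1-2\theta$, contradicting Lemma~\ref{LemGame}(iii).

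If an algorithm distinguished the two cases, we could run it in parallel on the whole list, until either one run answers (a) or all runs have answered (b). The first event occurs if the machine halts, and the second if it does not. This would decide the halting problem.
\end{IEEEproof}

In particular, thermal operations have no complete family of monotones that can be enumerated and evaluated to arbitrary precision by an algorithm. On the instances above, a search through such a family would find a violated monotone in case (b). A search through a countable dense subset of $\mathcal C_n$ would find an approximation better than $\varepsilon_0$ in case (a). Running both searches would distinguish the cases.

\section{Proof of Theorem~\ref{TheLaws}}
\label{SecLaws}
The main step concerns the partial trace. We use H\"older's inequality for Schatten quasi-norms, which holds for all positive exponents.

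\begin{lemma}
\label{LemTrace}
Let $c>0$ and $\alpha=1/(1+c)$. All states $\rho,\omega$ of a composite system $AB$ satisfy
\[
 \tr\big|\rho^{1/2}(\gamma_A\otimes\gamma_B)^c\,\omega^{1/2}\big|^\alpha\leq\tr\big|\rho_A^{1/2}\gamma_A^c\,\omega_A^{1/2}\big|^\alpha.
\]
\end{lemma}
\begin{IEEEproof}
By continuity we may assume that $\rho_A$ and $\omega_A$ are invertible. Write $\rho_A^{1/2}\gamma_A^c\omega_A^{1/2}=VM$ with $V$ unitary and $M>0$. The operators $Y_1:=M^{1/2}V^\dagger\rho_A^{-1/2}$ and $Y_2:=M^{1/2}\omega_A^{-1/2}$ satisfy
\[
 Y_1^\dagger Y_2=\gamma_A^c,\qquad Y_1\rho_AY_1^\dagger=Y_2\omega_AY_2^\dagger=M.
\]
Put $R_1:=(Y_1\otimes\gamma_B^{c/2})\rho^{1/2}$ and $R_2:=(Y_2\otimes\gamma_B^{c/2})\omega^{1/2}$. The left side of the claim is
\[
 \tr|R_1^\dagger R_2|^\alpha\leq\big(\tr(R_1R_1^\dagger)^\alpha\,\tr(R_2R_2^\dagger)^\alpha\big)^{1/2}.
\]
Each $R_jR_j^\dagger$ has the form $\gamma_B^{c/2}Z\gamma_B^{c/2}$ with $Z\geq0$ and $\tr_BZ=M$. Let $Z_i$ be the diagonal blocks of $Z$ in an eigenbasis of $M$. Their traces are the eigenvalues of $M$. Since $\alpha<1$, pinching does not decrease $\tr(\cdot)^\alpha$. Together with H\"older's inequality for $1/\alpha=c/2+1+c/2$ and $\tr\gamma_B=1$, this gives
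\[
 \tr(R_jR_j^\dagger)^\alpha\leq\sum_i\tr\big(\gamma_B^{c/2}Z_i\gamma_B^{c/2}\big)^\alpha\leq\sum_i(\tr Z_i)^\alpha=\tr M^\alpha,
\]
which is the right side of the claim.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{TheLaws}]
The function $Q_z$ is continuous, multiplicative under tensor products, invariant under energy-conserving unitaries, and equal to one on Gibbs states. For $z=c+it$ we have
\[
 Q_z(\rho)=\tr\big|\rho^{1/2}\gamma^c\omega^{1/2}\big|^\alpha,\qquad\omega:=\gamma^{it}\rho\gamma^{-it}.
\]
On a composite system, $\omega_A=\gamma_A^{it}\rho_A\gamma_A^{-it}$. By Lemma~\ref{LemTrace}, $Q_z$ therefore does not decrease under partial traces. Hence it does not decrease under thermal operations or their limits.

For $n$ copies, (\ref{eqLaws}) follows by taking $n$-th roots. With a catalyst we get $Q_z(\rho)Q_z(\chi)\leq Q_z(\sigma)Q_z(\chi)$. The factor $Q_z(\chi)$ can vanish only at zeros of the entire function $z\mapsto\tr(\chi\gamma_C^z)$, where $\gamma_C$ is the Gibbs state of the catalyst. This function equals one at $z=0$, so its zeros are isolated, and~(\ref{eqLaws}) follows by continuity in $z$.

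For the last claim, let $\gamma={\rm diag}(\frac12,\frac14,\frac14)$. The Kraus operators
\[
 \tfrac1{\sqrt2}\kb00+\kb11,\qquad\tfrac1{\sqrt2}\kb20,\qquad\kb02
\]
define a CGP channel. It maps the pure state $\rho$ with vector $(\ket0+\ket1)/\sqrt2$ to
\[
 \sigma=\kb\phi\phi+\tfrac14\kb22,\qquad\ket\phi=\tfrac12\ket0+\tfrac1{\sqrt2}\ket1.
\]
For $z=1+i\pi/\log2$ we have $\alpha=\frac12$ and $\gamma^z={\rm diag}(-\frac12,\frac14,\frac14)$. Thus $\tr(\rho\gamma^z)=-\frac18$ and $\bra\phi\gamma^z\ket\phi=0$, so $Q_z(\rho)=1/\sqrt8>1/4=Q_z(\sigma)$.
\end{IEEEproof}

\section{Conclusions}
\label{SecConclusions}
Gibbs preservation and covariance describe thermal operations up to an amount of work that depends only on the accuracy, and we have found the exact worst-case value of this amount. Any approximate protocol designed with CGP channels can therefore be realized with a heat bath at a bounded extra cost. In the thermodynamic limit this cost is negligible, and free energy and coherence act as two separate constraints on the conversion rate.

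Without that small investment the theory is very different. The relation on single copies, which for classical distributions is just majorization, becomes undecidable. The analogue of trumping is subject to laws that Gibbs preservation and covariance do not detect.

We have not shown that the conditions of Theorem~\ref{TheLaws}, together with the known ones, are sufficient, so a complete set of second laws for exact catalysts remains to be found. The channels in Theorem~\ref{TheMain}(ii) are tested on inputs entangled with a reference, and the worst-case error for transitions between single states may be smaller than $\varepsilon(w)$. Finally, our undecidability proof needs systems of unbounded size. It would be interesting to know whether exact convertibility is already undecidable for one fixed Hamiltonian.

\begin{thebibliography}{99}
\bibitem{Janzing} D.~Janzing, P.~Wocjan, R.~Zeier, R.~Geiss, and T.~Beth, \emph{Thermodynamic cost of reliability and low temperatures: tightening Landauer's principle and the second law}, Int.\ J.\ Theor.\ Phys.\ \textbf{39}, 2717 (2000).
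\bibitem{HO} M.~Horodecki and J.~Oppenheim, \emph{Fundamental limitations for quantum and nanoscale thermodynamics}, Nat.\ Commun.\ \textbf{4}, 2059 (2013).
\bibitem{BHORS} F.~G.~S.~L.~Brand\~ao, M.~Horodecki, J.~Oppenheim, J.~M.~Renes, and R.~W.~Spekkens, \emph{Resource theory of quantum states out of thermal equilibrium}, Phys.\ Rev.\ Lett.\ \textbf{111}, 250404 (2013).
\bibitem{MP} M.~P.~M\"uller and M.~Pastena, \emph{A generalization of majorization that characterizes Shannon entropy}, IEEE Trans.\ Inf.\ Theory \textbf{62}, 1711 (2016).
\bibitem{Klimesh} M.~Klimesh, \emph{Inequalities that collectively completely characterize the catalytic majorization relation}, arXiv:0709.3680.
\bibitem{Turgut} S.~Turgut, \emph{Necessary and sufficient conditions for the trumping relation}, J.\ Phys.\ A \textbf{40}, 12185 (2007).
\bibitem{Second} F.~G.~S.~L.~Brand\~ao, M.~Horodecki, N.~H.~Y.~Ng, J.~Oppenheim, and S.~Wehner, \emph{The second laws of quantum thermodynamics}, Proc.\ Natl.\ Acad.\ Sci.\ USA \textbf{112}, 3275 (2015).
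\bibitem{Mueller} M.~P.~M\"uller, \emph{Correlating thermal machines and the second law at the nanoscale}, Phys.\ Rev.\ X \textbf{8}, 041051 (2018).
\bibitem{LJR} M.~Lostaglio, D.~Jennings, and T.~Rudolph, \emph{Description of quantum coherence in thermodynamic processes requires constraints beyond free energy}, Nat.\ Commun.\ \textbf{6}, 6383 (2015).
\bibitem{Cwiklinski} P.~\'Cwikli\'nski, M.~Studzi\'nski, M.~Horodecki, and J.~Oppenheim, \emph{Limitations on the evolution of quantum coherences: towards fully quantum second laws of thermodynamics}, Phys.\ Rev.\ Lett.\ \textbf{115}, 210403 (2015).
\bibitem{GourEtAl} G.~Gour, D.~Jennings, F.~Buscemi, R.~Duan, and I.~Marvian, \emph{Quantum majorization and a complete set of entropic conditions for quantum thermodynamics}, Nat.\ Commun.\ \textbf{9}, 5352 (2018).
\bibitem{Ding} Y.~Ding, F.~Ding, and X.~Hu, \emph{Exploring the gap between thermal operations and enhanced thermal operations}, Phys.\ Rev.\ A \textbf{103}, 052214 (2021).
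\bibitem{Alexander} R.~Alexander, \emph{Gibbs-preserving covariant maps requiring large amounts of free energy}, arXiv:2612.02405.
\bibitem{OQP} Open Quantum Problems, Problem 46, \emph{Thermodynamic implementation of Gibbs-preserving maps} (2023).
\bibitem{FDOR} P.~Faist, F.~Dupuis, J.~Oppenheim, and R.~Renner, \emph{The minimal work cost of information processing}, Nat.\ Commun.\ \textbf{6}, 7669 (2015).
\bibitem{FBB} P.~Faist, M.~Berta, and F.~G.~S.~L.~Brand\~ao, \emph{Thermodynamic implementations of quantum processes}, Commun.\ Math.\ Phys.\ \textbf{384}, 1709 (2021).
\bibitem{HMKhintchine} U.~Haagerup and M.~Musat, \emph{On the best constants in noncommutative Khintchine-type inequalities}, J.\ Funct.\ Anal.\ \textbf{250}, 588 (2007).
\bibitem{PS} G.~Pisier and D.~Shlyakhtenko, \emph{Grothendieck's theorem for operator spaces}, Invent.\ Math.\ \textbf{150}, 185 (2002).
\bibitem{BKS} A.~S.~Bandeira, C.~Kennedy, and A.~Singer, \emph{Approximating the little Grothendieck problem over the orthogonal and unitary groups}, Math.\ Program.\ \textbf{160}, 433 (2016).
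\bibitem{ST} N.~Shiraishi and R.~Takagi, \emph{Recovery of the second law in fully quantum thermodynamics}, arXiv:2510.05642.
\bibitem{YS} T.~Yamanouchi and N.~Shiraishi, \emph{Optimal asymptotic pure-state conversion under thermal operations}, arXiv:2611.08974.
\bibitem{YT} K.~Yamaguchi and H.~Tajima, \emph{Quantifying symmetry breaking with metric adjusted quantum geometric tensors}, arXiv:2609.11926.
\bibitem{MIP} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, and H.~Yuen, \emph{MIP*=RE}, arXiv:2001.04383.
\bibitem{Dong} Y.~Dong, H.~Fu, A.~Natarajan, M.~Qin, H.~Xu, and P.~Yao, \emph{The computational advantage of MIP* vanishes in the presence of noise}, Proc.\ 39th Computational Complexity Conference (2024), arXiv:2312.04360.
\bibitem{DJ} K.~Dykema and K.~Juschenko, \emph{Matrices of unitary moments}, Math.\ Scand.\ \textbf{109}, 225 (2011).
\bibitem{HMFact} U.~Haagerup and M.~Musat, \emph{Factorization and dilation problems for completely positive maps on von Neumann algebras}, Commun.\ Math.\ Phys.\ \textbf{303}, 555 (2011).
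\bibitem{MR} M.~Musat and M.~R{\o}rdam, \emph{Non-closure of quantum correlation matrices and factorizable channels that require infinite dimensional ancilla}, Commun.\ Math.\ Phys.\ \textbf{375}, 1761 (2020).
\bibitem{MDSFT} M.~M\"uller-Lennert, F.~Dupuis, O.~Szehr, S.~Fehr, and M.~Tomamichel, \emph{On quantum R\'enyi entropies: a new generalization and some properties}, J.\ Math.\ Phys.\ \textbf{54}, 122203 (2013).
\bibitem{WWY} M.~M.~Wilde, A.~Winter, and D.~Yang, \emph{Strong converse for the classical capacity of entanglement-breaking and Hadamard channels via a sandwiched R\'enyi relative entropy}, Commun.\ Math.\ Phys.\ \textbf{331}, 593 (2014).
\bibitem{MS} J.~A.~Mingo and R.~Speicher, \emph{Free Probability and Random Matrices}, Springer, 2017.
\bibitem{MarvianSpekkens} I.~Marvian and R.~W.~Spekkens, \emph{How to quantify coherence: distinguishing speakable and unspeakable notions}, Phys.\ Rev.\ A \textbf{94}, 052324 (2016).
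\bibitem{HRS} J.~W.~Helton, R.~Rashidi Far, and R.~Speicher, \emph{Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints}, Int.\ Math.\ Res.\ Not.\ \textbf{2007}, rnm086 (2007).
\bibitem{HT} U.~Haagerup and S.~Thorbj{\o}rnsen, \emph{A new application of random matrices: ${\rm Ext}(C^*_{\rm red}(F_2))$ is not a group}, Ann.\ Math.\ \textbf{162}, 711 (2005).
\bibitem{KW} M.~Keyl and R.~F.~Werner, \emph{Estimating the spectrum of a density operator}, Phys.\ Rev.\ A \textbf{64}, 052311 (2001).
\bibitem{HM} M.~Hayashi and K.~Matsumoto, \emph{Quantum universal variable-length source coding}, Phys.\ Rev.\ A \textbf{66}, 022311 (2002).
\bibitem{KPS} S.-J.~Kim, V.~Paulsen, and C.~Schafhauser, \emph{A synchronous game for binary constraint systems}, J.\ Math.\ Phys.\ \textbf{59}, 032201 (2018).
\end{thebibliography}
\end{document}
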